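\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem*{mainS}{Main Theorem (Simplified form)}
\newtheorem*{mainG}{Main Theorem (General form)}
\newtheorem*{thmone}{Theorem 1}
\newtheorem*{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem*{propA}{Proposition A}
\newtheorem*{propB}{Proposition B}
\newtheorem*{propC}{Proposition C}
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Ch}{\widehat{\mathbb C}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\BB}{\mathcal B}
\newcommand{\BBt}{\widetilde{\mathcal B}}
\newcommand{\ov}{\overline}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\inte}{\operatorname{int}}
\renewcommand{\Re}{\operatorname{Re}}
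\renewcommand{\Im}{\operatorname{Im}}

\title{Periodic rays and bounded singular sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f$ be a transcendental entire function whose set of singular values is bounded. We show that every periodic ray of $f$ lands at a repelling or parabolic periodic point. Nothing is assumed about the number of singular values, their orbits, or the growth of $f$. This proves the conjecture that a periodic dynamic ray lands unless its cycle contains a singular value, and so supplies the landing hypothesis of the separation theorem of Benini and Fagella. The bound on the singular set cannot be dropped: we construct an entire function with an invariant ray which does not land even on the Riemann sphere.
\end{abstract}

\section{Introduction}

Let $f:\C\to\C$ be a transcendental entire function. The \emph{Fatou set} is the largest open set on which the iterates $f^n$ form a normal family, and the rest of the plane is the \emph{Julia set}. The \emph{escaping set} $I(f)$ consists of the points whose orbits tend to infinity. The set $S(f)$ of \emph{singular values} is the closure of the set of critical and finite asymptotic values; over its complement $f$ is a covering. The \emph{postsingular set} $P(f)$ is the closure of the union of the singular orbits. We work in the Eremenko--Lyubich class
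\[
\BB=\{f \text{ transcendental entire};\ S(f)\text{ is bounded}\},
\]
which is closed under composition. We write $\BBt$ for the class of finite compositions of functions of finite order in $\BB$.

The combinatorial study of polynomials starts from the theorem of Douady and Hubbard \cite{DH} that, when the Julia set is connected, all periodic external rays land. Functions in $\BBt$ have similar curves, called \emph{dynamic rays} \cite{R3S}. These are maximal injective curves $g:(0,\infty)\to I(f)$ such that the iterates map each \emph{tail} $g([t,\infty))$ injectively onto curves going to infinity, and tend to infinity uniformly on it. A dynamic ray is \emph{periodic} if some iterate maps one of its tails into itself, and it \emph{lands} if $g(t)$ converges as $t\to0$.

The polynomial proof uses the hyperbolic metric of the basin of infinity. For $f\in\BB$ there is no such basin, because $I(f)$ lies in the Julia set \cite{EL2}. One can use the complement of $P(f)$ instead, but $P(f)$ may contain the ray, and may even be the whole plane. The principal published results are the following.

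\begin{theorem}[Rempe]\
\begin{itemize}
\item[\rm (a)] If $P(f)$ is bounded, then all periodic rays of $f$ land \cite[Corollary B.4]{Re2}.
\item[\rm (b)] If $f(z)=e^z+c$ and $c\notin I(f)$, then all periodic rays of $f$ land \cite{Re1}.
\end{itemize}
\end{theorem}

Part (a) was first obtained for exponential maps by Schleicher and Zimmer \cite{SZ}; see also Deniz \cite{De}. It also suffices that the periodic rays avoid $P(f)$ \cite{Re2}. Benini and Rempe \cite{BR} proved a full analogue of the Douady--Hubbard theorem for bounded $P(f)$. Part (b) is proved in the parameter plane and depends on that plane having dimension one. For unbounded $P(f)$, the problem is recorded as open in \cite[Section 13]{BR} even for cosine maps.

The conjecture is that \emph{a periodic dynamic ray lands unless its cycle contains a singular value}; see \cite[Sections 1.1 and 2.2]{BF1} and \cite[Section 1]{BF4}. Landing of periodic rays is the standing hypothesis of the transcendental Goldberg--Milnor theorem of Benini and Fagella \cite{GM,BF2}. Through that theorem it enters their work on boundaries of Siegel disks \cite{BF1} and on the Fatou--Shishikura inequality \cite{BF3,BF4}. We prove the conjecture in full.

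\begin{mainS}
Let $f\in\BBt$ and let $g$ be a periodic dynamic ray. If no ray in the cycle of $g$ contains a singular value, then $g$ lands at a repelling or parabolic periodic point.
\end{mainS}

The set $S(f)$ may be uncountable and the singular orbits may be dense. The general form below also dispenses with the growth condition and allows singular values on the ray.

\subsection{Statement of results}

We use the following definition, taken from \cite{Re2,BR}.

\begin{definition}[Periodic rays]
An \emph{invariant ray} of $f$ is a continuous injective curve $\gamma:\R\to\C$ such that
\[
f(\gamma(t))=\gamma(t+1)\ \text{ for all } t,\qquad \gamma(t)\to\infty\ \text{ as } t\to+\infty .
\]
A \emph{ray of period $p$} is an invariant ray of $f^p$. It \emph{lands} at $z_0\in\Ch$ if $\gamma(t)\to z_0$ as $t\to-\infty$.
\end{definition}

Such a ray is allowed to pass through critical points.

\begin{mainG}
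Let $f\in\BB$ and let $\gamma$ be a ray of period $p$. Then $\gamma$ lands at a fixed point $z_0\in\C$ of $f^p$, and either $|(f^p)'(z_0)|>1$ or $(f^p)'(z_0)=1$.
\end{mainG}

Outside class $\BB$ a ray can land at infinity, as the real axis does for $z+e^z$. We show that it can also fail to land at all.

\begin{thmone}[A ray which does not land]
There is a transcendental entire function with an invariant ray $\gamma$, free of critical points, such that
\[
\liminf_{t\to-\infty}|\gamma(t)|<\infty\quad\text{and}\quad \limsup_{t\to-\infty}|\gamma(t)|=\infty .
\]
\end{thmone}

Thus an infinite singular set can prevent landing, but only if it is unbounded. Combined with \cite{BF2,BF4}, the Main Theorem has the following consequences.

\begin{corollary}
Let $f\in\BBt$ and suppose that no periodic dynamic ray contains a singular value.
\begin{itemize}
\item[\rm (a)] For each $p$, the rays fixed by $f^p$ and their landing points cut the plane into finitely many regions. Each region contains exactly one of the following objects: a fixed point of $f^p$ at which none of these rays lands, or an immediate parabolic basin invariant under $f^p$.
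\item[\rm (b)] Distinct periodic Fatou components are separated by a pair of periodic rays with a common landing point. No Cremer point lies on the boundary of a periodic Fatou component. Every parabolic point is the landing point of a periodic ray.
\item[\rm (c)] If $\Delta$ is a bounded invariant Siegel disk, then every bounded component of $\C\setminus\ov\Delta$ is eventually mapped into $\Delta$.
\item[\rm (d)] Suppose also that no singular orbit meets a periodic ray, and that at most $q<\infty$ singular orbits lie outside attracting and parabolic basins. Then the Cremer cycles, the cycles of Siegel disks and the repelling cycles at which no periodic ray lands number at most $q$ in total.
\end{itemize}
\end{corollary}

Beyond part (d), we do not study which repelling points are landing points. Nor do we treat the filaments of \cite{BR}, which replace rays when $I(f)$ contains no curves.

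The proof of the Main Theorem treats the two sides of an invariant ray $\gamma$ separately. A side is \emph{regular} if small one-sided neighborhoods can be pulled back univalently along $\gamma$ forever; see Section~\ref{sides} for the definition. There are three steps, and the first two hold for all transcendental entire functions.

\begin{propA}[Two regular sides]
If both sides of $\gamma$ are regular, then $\gamma$ lands at a fixed point of $f$ or at infinity.
\end{propA}

This is a normal family argument. That failure of univalence is the only obstruction to landing was observed by Rempe \cite[Corollary 5.3]{Re2}.

\begin{propB}[Barriers]
If a side of $\gamma$ is not regular, then there is an arc $\ell$ which leaves $\gamma$ on that side, goes to infinity without meeting $\gamma$ again, and satisfies $f(\ell)\cap\ell=\emptyset$.
\end{propB}

The proof is topological, in the spirit of Brouwer's theory of translation arcs \cite{Br}. The successive lifts of $\ell$ cut out pairwise disjoint strips along the ray. Their areas are summable, and this replaces all information about the individual singular values.

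\begin{propC}[An irregular side goes to infinity]
Let $f\in\BB$ and suppose that a side of $\gamma$ is not regular. Then for a dense set of $s\in\R$ there are arcs $\beta_n$, defined for all large $n$, which leave $\gamma(s-n)$ on that side, go to infinity without meeting $\gamma$ again, and satisfy $\min_{z\in\beta_n}|z|\to\infty$.
\end{propC}

Here we use the length--area method, much as in the proof of Gross's star theorem \cite{Ne}. The conclusion of Proposition C turns out to be incompatible with the expansion of $f$ near infinity, so both sides are regular.

\section{Preliminaries and tools}

In Sections 2--4, $f$ is a transcendental entire function and $\gamma$ is an invariant ray of $f$. We identify curves with their images, and write $\gamma[a,b]=\gamma([a,b])$ and
\[
\Gamma_t=\gamma[t,\infty).
\]
Each $\Gamma_t$ is closed and forward invariant. An \emph{arc to infinity} is an injective curve, defined on a half-open interval, which tends to $\infty$ at the open end. For any arc $\beta$, we denote by $\beta^\circ$ the arc with its endpoints removed. Closures and boundaries are taken in $\C$.

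\subsection{Lifting curves}

\begin{lem}[Lifts]\label{lifts}\
\begin{itemize}
\item[\rm (a)] Let $\beta$ be a compact arc or an arc to infinity, and let $z$ be a preimage of its initial point. There is an injective curve $\tilde\beta$ starting at $z$, with $f\circ\tilde\beta=\beta$, which either is defined on the whole parameter interval of $\beta$, or is an arc to infinity on which $f$ is bounded.
\item[\rm (b)] If $f$ is injective on a Jordan curve $J\subset\C$, then it maps the closed disk bounded by $J$ homeomorphically onto the closed disk bounded by $f(J)$.
\item[\rm (c)] A continuous map $g$ on a domain with $f\circ g=\mathrm{id}$ is holomorphic, and is determined by its value at one point.
\end{itemize}
\end{lem}

\begin{proof}
(a) Since $f$ is locally equivalent to $z^d$, a lift of an arc can be continued past any finite point. If a lift is defined on $[0,c)$, with $c$ in the parameter interval, then its limit set at $c$ is a connected subset of $f^{-1}(\beta(c))\cup\{\infty\}$, hence a point. So a maximal lift has the stated form.

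(b) By the argument principle, points inside $f(J)$ have one preimage inside $J$, and points outside have none. Since $f$ is open, points of $f(J)$ have none either.

(c) The map $g$ is holomorphic off a discrete set, hence everywhere. Then $g$ avoids the critical points, which gives uniqueness.
\end{proof}

By a \emph{lift} we always mean a curve as in (a). It is \emph{complete} in the first case. Every lift of an arc to infinity is an arc to infinity. If a lift meets a critical point it need not be unique, and any choice will do.

\subsection{The two sides of a ray}\label{sides}

For each $t_0$, the set $\Gamma_{t_0}\cup\{\infty\}$ is an arc in $\Ch$. By the Schoenflies theorem there is an orientation preserving homeomorphism $\Phi:\C\to\C$ with $\Phi(t)=\gamma(t)$ for $t\ge t_0$. We call it a \emph{straightening} of $\Gamma_{t_0}$. Near $\gamma(t)$, for $t>t_0$, the \emph{sides} $+$ and $-$ are the images under $\Phi$ of the upper and lower half-planes. As germs they do not depend on $\Phi$. An arc \emph{leaves $\gamma(t)$ on side $\eps$} if it starts at $\gamma(t)$ and an initial open segment of it lies on side $\eps$.

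A parameter $t$ is \emph{generic} if none of the points $\gamma(t+n)$, $n\in\Z$, is critical. All but countably many parameters are generic. At such a point $f$ is an orientation preserving local homeomorphism which respects $\gamma$ and its direction. Hence $f$ and its local inverse preserve sides there.

If a Jordan curve in $\Ch$ contains a subarc of $\gamma$, then one of its complementary domains lies on each side of that subarc.

\begin{lem}[Corners]\label{corner}
Suppose that, near $\gamma(t)$, a Jordan curve $J$ consists of one of the two subarcs of $\gamma$ issuing from $\gamma(t)$ and of an arc leaving $\gamma(t)$ on side $\eps$. Then the other subarc of $\gamma$ begins in the component of $\Ch\setminus J$ which lies on side $-\eps$ of the first one.
\end{lem}

\begin{proof}
In a straightening, take a small closed half-disk centered at $t$ on side $-\eps$, and remove the first subarc. What remains is connected and misses $J$.
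\end{proof}

\begin{definition}[Regular sides]
A \emph{half-disk over $[a,b]$ on side $\eps$} is a closed Jordan domain $H\subset\C$ with $\gamma[a,b]\subset\partial H$, whose interior lies on side $\eps$ of this arc. It \emph{pulls back} if there are continuous maps $g_n:H\to\C$ with
\[
g_0=\mathrm{id},\qquad f\circ g_{n+1}=g_n,\qquad g_n(\gamma(t))=\gamma(t-n)\quad(a\le t\le b).
\]
The side $\eps$ is \emph{regular} if, for every $t\in\R$, there are $m\in\Z$ and a half-disk on side $\eps$ over some $[a,b]$, with $a<t-m<b$, which pulls back.
\end{definition}

If $H$ pulls back, then $g_k(H)$ is a half-disk on the same side over $[a-k,b-k]$, and it pulls back too. So in the definition one may take any sufficiently large $m$. Moreover, if $\Gamma_T\cap H=\emptyset$, then all the $g_n$ omit $\Gamma_T$. By Montel's theorem they form a normal family in $\inte H$.

\subsection{Functions in class $\BB$ near infinity}

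In this subsection $f\in\BB$. By \cite[Lemma 1]{EL2} there is $R_0$ such that $S(f)\cup\{f(0)\}\subset\{|z|<R_0\}$ and
\begin{equation}\label{expansion}
|zf'(z)/f(z)|\ge2\quad\text{whenever } |f(z)|\ge R_0 .
\end{equation}

Let $P$ be a locally connected space, and let $g_n:P\to\C$ be continuous maps with $f\circ g_{n+1}=g_n$. On the set of $x\in P$ with $g_n(x)\to\infty$ we define an equivalence relation by
\[
x\sim y\iff \sum_{n\text{ large}}\big|\log|g_n(x)|-\log|g_n(y)|\big|<\infty .
\]

\begin{lem}[Backward orbits near infinity]\label{backward}
If $g_n(x)\to\infty$, then $x$ has a neighborhood on which $g_n\to\infty$ uniformly and all of whose points are equivalent to $x$.
\end{lem}

\begin{proof}
Choose $m$ with $|g_n(x)|\ge eR_0$ for $n\ge m$, and put $D_n=\{g_n(x)e^w;\ |w|<1\}$. This is a simply connected subset of $\{|z|>R_0\}$, so it carries a branch $\varphi_n$ of $f^{-1}$ sending $g_n(x)$ to $g_{n+1}(x)$. In the coordinates $w$, this branch fixes $0$ and has derivative of modulus at most $1/2$, by \eqref{expansion}. Let $P'$ be a connected neighborhood of $x$ with $g_m(P')\subset D_m$. By induction $g_{n+1}=\varphi_n\circ g_n$ on $P'$, and
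\[
\big|\log|g_n(y)|-\log|g_n(x)|\big|\le2^{m-n}\qquad(y\in P',\ n\ge m).\qedhere
\]
\end{proof}

We apply this to $P=\R$ and $g_n(t)=\gamma(t-n)$. Set
\[
E=\{t\in\R;\ \gamma(t-n)\to\infty\text{ as }n\to\infty\}.
\]
Both $E$ and the relation $\sim$ are invariant under integer translations.

\begin{cor}\label{notall}
If $t\in E$, then $t\not\sim t+1$. Moreover $E\ne\R$, so $\gamma$ does not land at infinity.
\end{cor}

\begin{proof}
If $t\sim t+1$, then the sequence $\log|\gamma(t-n)|$ has summable differences, so it cannot tend to infinity. The equivalence classes are open by Lemma~\ref{backward}, so if $E=\R$ there would be only one class.
\end{proof}

Fix $R>\max(R_0,|\gamma(0)|)$, and let $T$ be the largest parameter with $|\gamma(T)|=R$. The domain
\[
W=\{|z|>R\}\setminus\Gamma_T
\]
is simply connected. We call the components of $f^{-1}(W)$ \emph{fundamental domains}. Each of them is mapped conformally onto $W$. Note that we cut along the ray itself, so that fundamental domains are disjoint from $\Gamma_T$.

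\begin{lem}[Fundamental domains]\label{fund}\
\begin{itemize}
\item[\rm (a)] Only finitely many fundamental domains meet a given bounded set.
\item[\rm (b)] For $z$ in a fundamental domain $F$, we have $z\to\infty$ if and only if $f(z)\to\infty$.
\item[\rm (c)] Two arcs to infinity in $F$ can be joined by a path in $F$ which avoids any given bounded set.
\end{itemize}
\end{lem}

\begin{proof}
Every $w\in\ov W$ has a simply connected neighborhood, free of singular values, whose intersection with $W$ has at most two components. Hence every point of $\C$ has a neighborhood meeting at most two fundamental domains, which gives (a). For the same reason the inverse branch $W\to F$ is bounded near every $w\in\ov W$, which gives (b). Let $\Phi$ straighten $\Gamma_T$. For large $r$ the connected set $\Phi(\{|w|>r\}\setminus\R_+)$ lies in $W$ and contains all points of $W$ near infinity. Pulling it back to $F$ gives (c).
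\end{proof}

\section{Proof of Propositions A and B}

\begin{proof}[Proof of Proposition A]
Fix $t\in\R$. For large $m$ there are half-disks $H^+$ and $H^-$ on the two sides of $x=\gamma(t-m)$ which pull back. Let $D$ be the image under a straightening of a small disk centered at $t-m$. Its two halves lie in $H^+$ and $H^-$, and the two families of inverse branches agree on the dividing arc. By Lemma~\ref{lifts}(c) they define holomorphic branches $g_n$ of $f^{-n}$ on $D$. These omit a tail of $\gamma$, so they form a normal family.

Suppose that a subsequence $g_{n_k}$ has a nonconstant limit $g$. Then some neighborhood of $g(x)$ is contained in $g_{n_k}(D)$ for all large $k$. This neighborhood contains a point $w=g_{n_j}(x)$ of $\gamma$. So $f^{n_k}(w)\in D$ for all large $k$, although $w$ escapes. Hence all limit functions are constant.

By compactness of $[0,2]$, the spherical diameter of $\gamma[-n,-n+2]$ tends to zero. Every finite limit point of $\gamma(t)$ as $t\to-\infty$ is therefore fixed by $f$. The limit set in $\Ch$ is connected and countable, so it is a point.
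\end{proof}

\begin{proof}[Proof of Proposition B]
We shall also arrange that $\ell$ starts at a generic parameter.

Let $t_0$ be a parameter at which the definition of regularity fails for the side $\eps$. Let $\Phi$ straighten $\Gamma_{t_0-2}$, and put
\[
N=\Phi\big(\{|w-t_0-1|\le1/3\}\big),\qquad H=\Phi\big(\{|w-t_0|\le r,\ \eps\Im w\ge0\}\big).
\]
Choose $r<1/3$ so that $f(H)\subset N$ and $a=t_0-r$ is generic. Put $b=t_0+r$, and let $\delta\subset\partial H$ be the image of the semicircle, running from $\gamma(a)$ to $\gamma(b)$. Let $K=H\cup N\cup\Gamma_a$. In the straightening one sees that
\begin{equation}\label{K}
\begin{gathered}
H\cap N=\emptyset,\qquad \delta^\circ\cap\Gamma_{a-1}=\emptyset,\qquad \inte K\subset H\cup N,\\
\C\setminus K\text{ is connected and unbounded.}
\end{gathered}
\end{equation}

Put $\delta_0=\delta$, and let $\delta_{k+1}$ be a lift of $\delta_k$ starting at $\gamma(a-k-1)$. Say that $\delta_k$ \emph{closes} if it is complete and ends at $\gamma(b-k)$. If $\delta_1,\dots,\delta_k$ close, then applying $f^k$ shows that
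\begin{equation}\label{avoid}
\delta_k^\circ\cap\Gamma_{a-k-1}=\emptyset .
\end{equation}
So $\delta_k\cup\gamma[a-k,b-k]$ is a Jordan curve, and $f$ maps each of these curves homeomorphically onto the preceding one. If every $\delta_k$ closed, then $H$ would pull back by Lemma~\ref{lifts}(b). Hence there is a least $n\ge0$ such that $\delta_{n+1}$ does not close.

Put $t=a-n-1$. If $\delta_{n+1}$ is not complete, let $\ell=\delta_{n+1}$. Otherwise let $\ell$ be $\delta_{n+1}$ followed by a lift of $\Gamma_{b-n}$. In both cases $\ell$ is a lift of the arc $\delta_n\cup\Gamma_{b-n}$. It is an arc to infinity leaving $\gamma(t)$ on side $\eps$, and $f^{n+1}$ maps it injectively onto an initial part of the arc $\delta\cup\Gamma_b$.

\medskip
\noindent\emph{Claim 1. The arc $\ell^\circ$ is disjoint from $A=\Gamma_t\cup\delta_n$.}

An initial segment of $\ell^\circ$ misses $A$, since it lies on side $\eps$ and $\gamma(t)\notin\delta_n$. Suppose the claim fails, and let $z$ be the first point of $\ell^\circ$ in $A$. We have $f^{n+1}(\Gamma_t)=\Gamma_a$ and $f^{n+1}(\delta_n)\subset N$, and both sets miss $\delta^\circ$. Therefore $f^{n+1}(z)=\gamma(c)$ for some $c\ge b$.

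If $c=b$, then $z$ is the endpoint of $\delta_{n+1}$. Since $\gamma(b)\notin N$, we must have $z\in\Gamma_t$, and so $z=\gamma(b-n-1)$. This says that $\delta_{n+1}$ closes, which is false. Hence $c>b$.

The part of $\ell$ up to $z$, together with an arc in $A$ from $z$ to $\gamma(t)$, is a Jordan curve $J$ with $f^{n+1}(J)\subset K$. Let $U$ be the disk it bounds. Then $f^{n+1}(U)$ is a bounded open set whose boundary lies in $K$. By \eqref{K} it is contained in $\inte K\subset H\cup N$. Taking closures, we obtain
\[
\gamma[b,c]\subset f^{n+1}(J)\subset H\cup N .
\]
But the points of $\gamma$ just beyond $\gamma(b)$ lie in neither $H$ nor $N$. This proves Claim 1.

Since $f(\ell)\subset A\setminus\{\gamma(t)\}$, it follows that $f(\ell)\cap\ell=\emptyset$.

\medskip
\noindent\emph{Claim 2. The arc $\ell$ is disjoint from $\gamma(-\infty,t)$.}

By Claim 1, $L=\ell\cup\Gamma_t$ together with $\infty$ is a Jordan curve. Let $O$ be the component of $\C\setminus L$ on side $\eps$ of $\Gamma_t$, and let $V$ be the other one. The arc $\delta_n$ leaves $\gamma(t+1)$ on side $\eps$, and $\delta_n^\circ$ misses $L$ by \eqref{avoid} and Claim 1. Hence $\delta_n^\circ\subset O$. By Lemma~\ref{corner}, $\gamma(s)\in V$ for $s<t$ close to $t$.

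If the claim fails, let $s<t$ be the largest parameter with $\gamma(s)\in L$. Then $\gamma(s)\in\ell^\circ$, so $\gamma(s+1)\in\delta_n^\circ\cup\Gamma_{b-n}$. As $s+1<b-n$, we get $\gamma(s+1)\in\delta_n^\circ\subset O$. On the other hand, $\gamma(s+1)\in\gamma(s,\infty)\subset V\cup L$ by the choice of $s$. This contradiction proves Claim 2 and the proposition.
\end{proof}

\section{Proof of Proposition C}

Let $f\in\BB$ and suppose that the side $\eps$ is not regular. Let $\ell_0$ be the arc given by Proposition B. After translating the parameter, $\ell_0$ starts at $\gamma(0)$ and $0$ is generic.

Let $\ell_{n+1}$ be a lift of $\ell_n$ starting at $\gamma(-n-1)$. Each $\ell_n$ is an arc to infinity which leaves $\gamma$ on side $\eps$ and does not meet it again. Also $\ell_{n+1}\cap\ell_n=\emptyset$, because $f^{n+1}$ maps these arcs into $\ell_0$ and $f(\ell_0)$ respectively.

Let $O_n$ and $V_n$ be the components of the complement of $\ell_n\cup\Gamma_{-n}$, with $O_n$ on side $\eps$ of $\Gamma_{-n}$. By Lemma~\ref{corner}, $\gamma(-\infty,-n)\subset V_n$. Hence $\gamma[-n-1,-n]\cup\ell_{n+1}$ is a crosscut of $V_n$. It divides $V_n$ into $V_{n+1}$ and a Jordan domain $\Sigma_n\subset O_{n+1}$ with
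\[
\partial\Sigma_n=\ell_n\cup\gamma[-n-1,-n]\cup\ell_{n+1}.
\]
We call $\Sigma_n$ the $n$-th \emph{strip}. It lies on side $\eps$ of $\gamma[-n-1,-n]$. We have $\Sigma_n\subset V_k$ for $k\le n$, and $\Sigma_n\subset O_k$ for $k>n$. So the strips are disjoint from each other and from $\gamma$. Since $f(\partial\Sigma_{n+1})\subset\partial\Sigma_n$,
\begin{equation}\label{trap}
\text{a connected subset of $f^{-k}(\Sigma_n)$ which meets $\Sigma_{n+k}$ is contained in $\Sigma_{n+k}$.}
\end{equation}

Let $\Pi=\{x+iy;\ 0\le x\le1,\ y\ge0\}$. By Carath\'eodory's theorem there is a homeomorphism $\phi_n:\Pi\to\ov{\Sigma_n}$, conformal in the interior, which maps $[0,1]$ onto $\gamma[-n-1,-n]$ and tends to infinity as $y\to\infty$. In particular $\phi_n(x+iy)\in W$ for all large $y$, uniformly in $x$.

We say that a fundamental domain $F$ \emph{ends in} $\Sigma_n$ if $F\cap\Sigma_n$ contains an arc to infinity.

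\begin{lem}\label{finite}
Each fundamental domain ends in only finitely many strips.
\end{lem}

\begin{proof}
Suppose that $F$ ends in $\Sigma_n$ and in infinitely many other strips. We show that the side $\eps$ is then regular.

Let $k>n$. Then $F$ contains an arc to infinity in $O_k$ and another in $V_k$. By Lemma~\ref{fund}(c), $F$ meets $\ell_k\cup\Gamma_{-k}$ in an unbounded set. Since $F\cap\Gamma_T=\emptyset$, the set $F\cap\ell_k$ is unbounded. By Lemma~\ref{fund}(b), $f$ is unbounded on $\ell_k$, so $\ell_k$ is a complete lift of $\ell_{k-1}$. A terminal part of $\ell_{k-1}$ lies in $W$. Hence a terminal part of $\ell_k$ lies in a single fundamental domain, which must be $F$.

Thus $f:\partial\Sigma_{k+1}\to\partial\Sigma_k$ is a homeomorphism for $k>n$, and near infinity its inverse is the branch $W\to F$. For large $Y$ consider the quadrilateral $Q_Y=\phi_k(\Pi\cap\{y\le Y\})$. Lift three of its sides into $\partial\Sigma_{k+1}$, and lift the top side by the branch $W\to F$. These lifts agree at the corners, so they form a Jordan curve. By Lemma~\ref{lifts}(b) they extend to a continuous branch of $f^{-1}$ on $Q_Y$.

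The branches for different $Y$ agree near a generic point of the bottom side, and hence everywhere. Using \eqref{trap}, we obtain a continuous branch
\[
h_k:\ov{\Sigma_k}\to\ov{\Sigma_{k+1}},\qquad h_k(\gamma(t))=\gamma(t-1).
\]
The maps $h_k$ and $h_{k+1}$ agree on $\ell_{k+1}$. So their compositions pull back every half-disk contained in $\ov{\Sigma_k}\cup\ov{\Sigma_{k+1}}$. This set contains $V_k\cap O_{k+2}$, and therefore contains a half-disk on side $\eps$ around $\gamma(t)$ for each $t\in(-k-2,-k)$. The side $\eps$ is regular, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition C]
Let $\rho_n\in[0,\infty]$ be the infimum of $|z|$ over the union of all fundamental domains which end in $\Sigma_n$. By Lemmas~\ref{fund}(a) and~\ref{finite}, $\rho_n\to\infty$. Fix $m$ with $\rho_n>R$ for all $n\ge m$. Write $\phi=\phi_m$, and fix $Y>0$ with $\phi(x+iy)\in W$ for $y\ge Y$.

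For $0<x<1$, the arc $\beta_0^x(y)=\phi(x+iy)$ starts at a point $\gamma(s(x))$, where $s$ is a homeomorphism from $(0,1)$ onto $(-m-1,-m)$. We discard the countably many $x$ for which $s(x)$ is not generic or $\beta_0^x$ contains a critical value of an iterate of $f$. For the remaining $x$, let $\beta^x_{n+1}$ be the lift of $\beta^x_n$ starting at $\gamma(s(x)-n-1)$.

Then $\beta_n^x$ is an arc to infinity, defined on an interval $[0,y_n(x))$ with $y_n(x)\le\infty$. It leaves $\gamma$ on side $\eps$. By \eqref{trap} it lies in $\Sigma_{m+n}$, apart from its initial point, so it does not meet $\gamma$ again. We estimate separately its \emph{outer part} $y\ge Y$, which may be empty, and its \emph{inner part} $y<Y$.

\medskip
\noindent\emph{The outer part is far away.} Suppose that $\beta_k^x[Y,\infty)$ is defined and lies in $W$, as is the case for $k=0$. If $y_{k+1}(x)>Y$, then $\beta^x_{k+1}[Y,\infty)$ is defined and lies in a fundamental domain. This domain ends in $\Sigma_{m+k+1}$, so
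\[
\beta^x_{k+1}[Y,\infty)\subset\{|z|\ge\rho_{m+k+1}\}\setminus\gamma\subset W .
\]
By induction, for $n\ge1$ the outer part of $\beta_n^x$ is contained in $\{|z|\ge\rho_{m+n}\}$.

\medskip
\noindent\emph{The inner part is short.} Let $\lambda_n(x)$ be its spherical length. Let $G_n$ be the set of points $x+iy$, with $0<x<1$ and $0<y<Y$, such that $f^n$ is locally injective at $\gamma(s(x)-n)$ and its local inverse continues analytically along $\beta^x_0[0,y]$. The set $G_n$ is open, and the continuation defines a holomorphic map $u_n$ on it with $f^n\circ u_n=\phi$. In particular $u_n$ is injective. By \eqref{trap} it takes values in $\Sigma_{m+n}$.

If $x$ has not been discarded, then $y\mapsto u_n(x+iy)$ parametrizes the inner part of $\beta_n^x$. Writing $u_n^\#$ for the spherical derivative, the Cauchy--Schwarz inequality gives
\[
\int_0^1\lambda_n(x)^2\,dx\le Y\iint_{G_n}(u_n^\#)^2\,dx\,dy\le Y\operatorname{area}(\Sigma_{m+n}),
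\]
where the area is spherical. The strips are pairwise disjoint, so the right-hand side is summable over $n$. Hence $\lambda_n(x)\to0$ for almost every $x$.

\medskip
The inner part of $\beta_n^x$ either tends to infinity or ends on the outer part. So for almost every $x$ the whole arc $\beta^x_n$ converges to infinity as $n\to\infty$. The corresponding parameters $s(x)$ are dense in $(-m-1,-m)$. Their integer translates have the same property, and are dense in $\R$.
\end{proof}

\section{Proof of the Main Theorem}

\begin{proof}[Proof of the general form]
Since $f^p\in\BB$, we may assume that $p=1$. We first show that both sides of $\gamma$ are regular. Suppose that the side $\eps$ is not. By Proposition C, the set $E$ is then dense in $\R$.

\medskip
\noindent\emph{Case 1: the side $-\eps$ is regular.}
Let $H$ be a half-disk on that side, over $[a,b]$, which pulls back by maps $g_n$. Let $s,s'\in E\cap(a,b)$. By Lemma~\ref{backward} with $P=H$, we have $g_n\to\infty$ on a nonempty open subset of $\inte H$. By normality the same holds on all of $\inte H$. The set $\inte H\cup\{\gamma(s),\gamma(s')\}$ is connected and the equivalence classes in it are open. Therefore $s\sim s'$.

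By regularity, every real number thus has a neighborhood in which all points of $E$ are equivalent. Since $E$ is dense and $\R$ is connected, $E$ consists of a single class. This contradicts Corollary~\ref{notall}.

\medskip
\noindent\emph{Case 2: neither side is regular.}
Choose $s$ and arcs $\beta_n^+$ as in Proposition C for the side $+$. Then $s\in E$, and by Lemma~\ref{backward} we have $\gamma(t-n)\to\infty$ uniformly for $t$ in an interval around $s$. In this interval choose $s'<s$ and arcs $\beta_n^-$ as in Proposition C for the side $-$.

Follow $\gamma[s'-n,s-n]$, continue along $\beta_n^+$ until it first meets $\beta_n^-\cup\{\infty\}$, and return along $\beta_n^-$. This is a Jordan curve $J_n\subset\Ch$ which meets $\gamma$ only in $\gamma[s'-n,s-n]$, and $J_n\to\infty$ as $n\to\infty$. The two arcs $\beta_n^\pm$ leave $\gamma$ on opposite sides. By Lemma~\ref{corner}, $J_n$ separates $\gamma(-\infty,s'-n)$ from $\gamma(s-n,\infty)$.

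Let $M>|\gamma(0)|$. For large $n$, the disk $\{|z|<M\}$ misses $J_n$ and meets $\gamma(s-n,\infty)$. So it misses $\gamma(-\infty,s'-n)$. Hence $\gamma$ lands at infinity, again contradicting Corollary~\ref{notall}.

\medskip
Both sides are therefore regular. By Proposition A and Corollary~\ref{notall}, $\gamma$ lands at a fixed point $z_0\in\C$. This point is neither on $\gamma$ nor attracting, because the points of $\gamma$ escape. The Snail Lemma \cite[Lemma 16.2]{Mi} says that if a path converges to a fixed point without meeting it, and the map moves points along the path towards the fixed point, then the multiplier has modulus less than $1$ or equals $1$. Applied to the local inverse of $f$ at $z_0$, it gives $|f'(z_0)|>1$ or $f'(z_0)=1$.
\end{proof}

\begin{proof}[Proof of the simplified form]
Some iterate $f^p$ maps a tail of $g$ injectively into itself, without fixed points. We may parametrize this tail as $\gamma:[0,\infty)\to\C$ with $f^p(\gamma(t))=\gamma(t+1)$. Now pull it back around the cycle, one application of $f$ at a time. Each curve obtained is a tail of a ray in the cycle, so it contains no singular value. Hence the next lift is complete and free of critical points.

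This extends $\gamma$ to $\R$. The extension is injective, because $\gamma(s)=\gamma(t)$ implies $\gamma(s+n)=\gamma(t+n)$ for all $n\ge0$. By the general form, $\gamma$ lands at a repelling or parabolic periodic point. That point does not escape, so $\gamma$ is all of $g$.
\end{proof}

\begin{proof}[Proof of the Corollary]
By the simplified form, all periodic rays land. Under that assumption, parts (a) and (b) are \cite[Theorem C and Corollary D]{BF2}, and part (d) is \cite[Main Theorem]{BF4}.

By \cite[Corollary E]{BF2}, a component as in (c) is either preperiodic to $\Delta$ or a wandering domain. Its orbit is bounded by the maximum principle. But entire functions have no wandering domains with bounded orbit. This was proved independently by Ye and in \cite{DPU,PRW}, using the area method of \cite{Ye}.
\end{proof}

\section{Proof of Theorem 1}

We use successive approximation, a method introduced into dynamics in \cite{EL1}. We start with the map $2z$ and its invariant ray $i\R_+$. At each step we pull a long horizontal finger out of the next fundamental segment of the ray.

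\begin{lem}[Pulling out a finger]\label{finger}
Let $\alpha$ be a compact subset of the upper half-plane, and let $a\in\alpha$ have maximal real part. Let $A$ be the union of the half-line $a+[0,\infty)$ and its complex conjugate. For any $\eta,X>0$ there are an entire function $\psi$, real on $\R$, and a holomorphic function $\chi$ near $\alpha$ with $\psi\circ\chi=\mathrm{id}$, such that:
\begin{itemize}
\item[\rm (a)] $|\psi(z)-z|<\eta$ and $|\psi'(z)-1|<\eta$ whenever $\dist(z,A)\ge\eta$;
\item[\rm (b)] for $w\in\alpha$, the point $\chi(w)$ is within $\eta$ of $w$ if $|w-a|\ge\eta/2$, and within $\eta$ of $a+[0,\infty)$ otherwise;
\item[\rm (c)] $\Re\chi(a)>X$.
\end{itemize}
\end{lem}

\begin{proof}
Let $0<\sigma<\kappa$ be small, and put $c=a+\sigma$ and $d(w)=\big||\Im w|-\Im a\big|$. With principal logarithms, define
\[
\chi_0(w)=w+\kappa\log\frac{c+2\kappa-w}{c-w}+\kappa\log\frac{\bar c+2\kappa-w}{\bar c-w}.
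\]
Then $|\Im(\chi_0(w)-w)|<2\pi\kappa$, and $\chi_0(w)-w\to0$ as $w\to\infty$. We have
\[
\chi_0'(w)=1+\frac{\kappa}{c-w}+\frac{\kappa}{\bar c-w}-\frac{\kappa}{c+2\kappa-w}-\frac{\kappa}{\bar c+2\kappa-w}.
\]
So $\Re\chi_0'>0$ on the half-plane $\{\Re w<\Re c\}$ and on the three convex components of $\{d>4\kappa\}$. Hence $\chi_0$ is injective on each of these sets. Two points with the same image differ in height by less than $13\kappa$. It follows that $\chi_0$ is injective on a neighborhood of
\[
C=\{\Re w\le\Re a+\sigma/2\}\cup\{d\ge20\kappa\}.
\]

The set $C$ is the plane minus two half-strips, so $\chi_0(C)$ is the plane minus two unbounded Jordan domains. Its complement in $\Ch$ is connected, and locally connected at $\infty$. On such a closed set every holomorphic function is a uniform limit of entire functions, by Arakelyan's theorem \cite[Chapter IV]{Ga}. Let $\psi$ approximate $\chi_0^{-1}$ on $\chi_0(C)$. Averaging $\psi(z)$ with $\ov{\psi(\bar z)}$ makes it real on $\R$. Since $\psi\circ\chi_0$ is as close to the identity on $C$ as we wish, $\chi=\chi_0\circ(\psi\circ\chi_0)^{-1}$ is defined near $\alpha$ and is as close to $\chi_0$ as we wish.

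As $\kappa\to0$, the map $\chi_0$ tends to the identity outside any neighborhood of $\{a,\bar a\}$, uniformly in $w$ and $\sigma$. Also $\Re\chi_0(w)\ge\Re w$ on $\alpha$. For small $\kappa$ this gives (b), and it gives (a) by Rouch\'e's theorem and Cauchy's estimate. Finally $\Re\chi_0(a)\ge\Re a+\kappa\log(2\kappa/\sigma)$, which gives (c) for small $\sigma$. We choose $\kappa$, then $\sigma$, and then the approximation.
\end{proof}

\begin{proof}[Proof of Theorem 1]
We construct entire functions $f_n$, real on $\R$, and $C^1$ curves $\alpha_n:[0,1]\to\{\Im z>0\}$ with $f_n(\alpha_n(0))=\alpha_n(1)$. They define curves $\gamma_n:[-n,1]\to\C$ by
\[
\gamma_n(t-n+k)=f_n^k(\alpha_n(t))\qquad(0\le t\le1,\ 0\le k\le n).
\]
We also choose heights $3/4=y_1>y_2>\dots>0$ and abscissas $x_1=-\infty$ and $x_k>1$ for $k\ge2$. Put
\begin{align*}
S_k&=\big\{\Re z>x_k,\ \big||\Im z|-y_k\big|<y_k/10\big\},\\
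U_n(\theta)&=\big\{z;\ |\Im z|<\theta y_k\text{ for every }k\le n\text{ with }\Re z\ge x_k\big\}.
\end{align*}
The sets $U_n(\theta)$ are open. We require the following.
\begin{itemize}
\item[(i)] For some $\mu_n>0$, both $|f_n(z)-2z|$ and $|f_n'(z)-2|$ are at most $0.01-\mu_n$ within distance $\mu_n$ of $\C\setminus(S_1\cup\dots\cup S_n)$.
\item[(ii)] We have $\alpha_n\subset U_n(1.5)$. The point $z_n=\alpha_n(0)$ lies in $U_n(0.8)$, and $|z_n|\le1$.
\item[(iii)] If $n\ge1$, then $M_n=\max\Re\alpha_n\ge10n$, and all points of $\gamma_n$ with real part at least $M_n/3$ have imaginary part in $(0.9y_n,1.1y_n)$.
\end{itemize}
We start with $f_0(z)=2z$ and $\alpha_0(t)=i(1+t)$.

\medskip
\noindent\emph{Lifting the last segment.}
The closure of $U_n(0.8)$ misses $S_1,\dots,S_n$, and contains the vertical segment from each of its points to $\R$. By (i), on this closure
\[
1.99\le\Im f_n(z)/\Im z\le2.01\qquad(\Im z\ne0).
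\]
Moreover $\Re z\ge x_k$ implies $\Re f_n(z)\ge x_k$ there. Since $1.5/1.99<0.8$, no boundary point of $U_n(0.8)$ is mapped into $U_n(1.5)$. By (i) and (ii), $\alpha_n$ therefore has a complete $C^1$ lift $\alpha\subset U_n(0.8)$ under $f_n$ with $\alpha(1)=z_n$. It lies in the upper half-plane, and $|\alpha(0)|<0.6$.

If $n=0$, let $a=3i/4$. If $n\ge1$, let $a$ be a point of $\alpha$ with maximal real part, and put $x_{n+1}=\Re a-1$ and $y_{n+1}=\Im a$. In this case $\Re a\ge M_n/2-0.005$, so $\Re a>M_n/3$ and $x_{n+1}>3n$. By (iii), all points of $\alpha$ with real part at least $\Re a-2$ have imaginary part in $(0.44y_n,0.56y_n)$.

In both cases it follows that $\alpha\subset U_{n+1}(1.5)$ and $\alpha(0)\in U_{n+1}(0.8)$. The set $A$ of Lemma~\ref{finger} misses $\gamma_n$, and has a uniform neighborhood contained in $S_{n+1}\cap U_{n+1}(1.5)$. Also, $a$ is not an endpoint of $\alpha$.

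\medskip
\noindent\emph{The inductive step.}
Fix $X>10(n+1)$ with $X/3>1+\max\Re(\gamma_n\cup\alpha)$. Fix a smooth function $\tau$ with $\tau(1)=1$, supported in a small interval ending at $1$ on which $\alpha\ne a$. Apply Lemma~\ref{finger} with a small $\eta$, and set
\[
f_{n+1}=f_n\circ\psi,\qquad \alpha_{n+1}=\chi\circ\alpha+\big(z_n-\chi(z_n)\big)\tau .
\]
Then $f_{n+1}(\alpha_{n+1}(0))=z_n=\alpha_{n+1}(1)$. For small $\eta$, condition (i) for $n+1$ follows from part (a) of the lemma, and conditions (ii) and (iii) follow from parts (b) and (c).

Off the support of $\tau$ we have $f_{n+1}\circ\alpha_{n+1}=\alpha_n$. On the support, $f_{n+1}\circ\alpha_{n+1}\to\alpha_n$ in $C^1$ as $\eta\to0$. Moreover $f_{n+1}\to f_n$ locally uniformly off $A$. So we can choose $\eta$ such that $\gamma_{n+1}$ and $\gamma_n$ differ by less than $2^{-n}/100$ in $C^1$ on each integer interval of $[-n,1]$. For $n\ge1$ we also require $|f_{n+1}-f_n|<2^{-n}$ on $\{|z|\le n\}$.

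\medskip
\noindent\emph{The limit.}
The $f_n$ converge to an entire function $f$. The $\gamma_n$ converge to a piecewise $C^1$ curve $\gamma$ on $(-\infty,1]$ with $f(\gamma(t))=\gamma(t+1)$ for $t\le0$. Extend $\gamma$ to $\R$ by this relation. By (ii) and (iii), for $n\ge1$,
\[
|\gamma(-n)|\le2,\qquad \max\Re\gamma[-n,-n+1]\ge10n-1 .
\]

It remains to check that $\gamma$ is an invariant ray. We have $|f(z)-2z|\le0.01$ for $\Im z\ge0.825$, and on $[0,1]$ the curve $\gamma$ is within $0.02$ of $i(1+t)$ in $C^1$. Hence $\Im\gamma\ge0.97\cdot2^k$ on $[k,k+1]$ for $k\ge0$. By Cauchy's estimate,
\[
\sum_{k\ge0}|f'(\gamma(t+k))-2|<0.1\qquad(0\le t\le1).
\]
So $\Im\gamma'>0$ on $[0,\infty)$. Thus $\gamma$ is injective on $[0,\infty)$ and tends to infinity. By invariance it is injective on $\R$. The identity $f'(\gamma(t))\gamma'(t)=\gamma'(t+1)$ shows inductively that $\gamma$ contains no critical point.

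Finally, $f(z)-2z$ is bounded on a half-plane. If $f$ were a polynomial, it would be $2z$ plus a constant, and $\gamma$ would land. So $f$ is transcendental.
\end{proof}

\end{document}
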